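\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}

\newcounter{theo}
\newtheorem{thr}{Theorem}
\newtheorem{lmm}[theo]{Lemma}
\newtheorem{prp}[theo]{Proposition}
\newtheorem{rmrk}[theo]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\SL}{\mathrm{PSL}(2,\mathbb{R})}
\newcommand{\M}{\mathscr{M}_{\sigma^2}}
\newcommand{\Mt}{\widetilde{\mathscr{M}}_{\sigma^2}}
\newcommand{\Schw}{\mathcal{S}}
\newcommand{\Dir}{\mathcal{D}}
\newcommand{\Obs}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\Ir}{I^{\mathrm{ren}}}
\newcommand{\ff}{\mathsf{f}}
\newcommand{\PP}{\mathsf{P}}
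\newcommand{\eps}{\varepsilon}
\renewcommand{\d}{\mathop{}\!\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\sinc}{sinc}
\DeclareMathOperator{\arccosh}{arccosh}

\title{The Schwarzian Field Theory Coupled to a Conformal Field Theory\\ and its Flow to the SLE Loop Measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct the Schwarzian Field Theory coupled to a two-dimensional conformal field theory of central charge $c$, which models a near-extremal black hole in equilibrium with a bath.
Using reflection positivity, we prove an infrared bound that is uniform in the Schwarzian coupling.
For every $c>25$ we deduce that the theory has a low energy limit, and that this limit is the $\mathrm{SLE}_\kappa$ loop measure with $\kappa<4$ and $c=13+24/\kappa+3\kappa/2$.
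We also compute the limiting correlation functions in the bath.
They are those of the vacuum Ishibashi state, which proves a prediction of Almheiri, Lao and Maldacena in this range of $c$.
\end{abstract}

\section{Introduction and main results}

\subsection{Introduction}

The Schwarzian Field Theory governs the boundary of Jackiw--Teitelboim (JT) gravity in the disk, and with it the low energy dynamics of near-extremal black holes.
It was constructed in \cite{BLW} as a finite measure $\M$ on $\Diff^1(\T)/\SL$, and Losev \cite{Los24} computed a family of correlation functions that characterises this measure.
These results concern an isolated black hole.
To let the black hole radiate, one places a conformal field theory (CFT) of central charge $c$ on the disk and lets it propagate into a non-gravitating bath.
This is the model used to derive the Page curve in \cite{AEMM,AHMST}.

In the coupled model the field $\phi$ prescribes how the boundary of the bath is glued to the boundary of the disk.
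The CFT lives on the resulting sphere.
Its partition function is proportional to $e^{-cI(\phi)/24}$, where $I$ is the Loewner energy, or universal Liouville action; see \cite[Section 2 and Appendix A.3]{ALM}.
The formal measure is therefore
\begin{equation}\label{eqFormal}
\exp\left\{-\frac{c}{24}I(\phi)+\frac1{\sigma^2}\int_\T\big[\Schw_\phi+2\pi^2\phi'^{\,2}\big]\d\tau\right\}\frac{\prod_\tau \d\phi(\tau)/\phi'(\tau)}{\SL},
\end{equation}
where $\Schw_\phi$ is the Schwarzian derivative.
The parameter $\sigma^2$ is proportional to the inverse temperature of the black hole, so the low energy limit is $\sigma\to\infty$.

Almheiri, Lao and Maldacena \cite{ALM} recently argued that the Schwarzian term can be dropped in this limit.
They predict that the disk then acts on the bath as the vacuum Ishibashi state, and that the two-point function of a primary field in the bath is the Virasoro vacuum block.
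They checked this at leading order in $1/c$.
It is not evident that the limit exists at all.
For $c=0$ it degenerates, since $\phi$ concentrates on jump processes \cite{Los26}.
(In \cite{Los26} the regime $\sigma\to\infty$ is called high temperature, in the sense of statistical mechanics.)

In this paper we construct the measure \eqref{eqFormal} for all $c\ge0$ and $\sigma>0$, and determine its low energy limit for every $c>25$.
The limit is the loop measure of Schramm--Loewner evolution (SLE), and its correlation functions are the ones predicted in \cite{ALM}.
The main step is an infrared bound, which holds uniformly in $\sigma$ and involves no expansion in $1/c$.

\subsection{The coupled measure}

Let $\D$ be the unit disk and $\D^*=\widehat\C\setminus\overline\D$.
We think of $\D$ as the gravitating region and of $\D^*$ as the bath, and we identify $\T=\R/\mathbb Z$ with their common boundary.
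Let $\JJ$ be the space of conformal maps
\[
g(z)=z+\sum_{n\ge1}b_nz^{-n}
\]
on $\D^*$ that extend to continuous injections of $\overline{\D^*}$, with the topology of uniform convergence.
We write $\Omega$ for the bounded domain enclosed by the Jordan curve $g(\T)$.

For $\phi\in\Diff^1(\T)$ there is a unique $g\in\JJ$ and a unique conformal map $f:\D\to\Omega$ with $f\circ\phi=g$ on $\T$.
This is conformal welding.
The map $g$ determines, and is determined by, the class of $\phi$ modulo post-composition with $\SL$.
The Loewner energy is
\begin{equation}\label{eqDefI}
I(\phi)=\frac1\pi\int_\D\Big|\frac{f''}{f'}\Big|^2+\frac1\pi\int_{\D^*}\Big|\frac{g''}{g'}\Big|^2-4\theta(\phi),\qquad \theta(\phi)=\log\Big|\frac{g'(\infty)}{f'(0)}\Big|.
\end{equation}
It is infinite $\M$-almost everywhere, because $\log\phi'$ is only as regular as Brownian motion.
Let $\phi^{(N)}$ be a diffeomorphism such that $\log(\phi^{(N)})'$ is, up to a constant, the $N$-th partial Fourier sum of $\log\phi'$.

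\begin{thr}\label{thrConstruction}
Let $\sigma>0$. The limit
\[
\Ir(\phi)=\lim_{N\to\infty}\Big(I\big(\phi^{(N)}\big)-\frac{\sigma^2}{2\pi^2}\log N\Big)
\]
exists for almost every $\phi$ and depends only on the class of $\phi$.
Moreover, $\int e^{-p\Ir}\d\M<\infty$ for every $p>0$.
\end{thr}

For $c\ge0$ we define $\nu_{\sigma,c}$ to be the probability measure proportional to $e^{-c\Ir/24}\d\M$.
We also regard it as a measure on $\JJ$, and write $\E_{\sigma,c}$ for its expectation.

The bath analogue of the cross-ratio observables of \cite{Los24} is
\[
\chi(z,w)=(|z|^2-1)(|w|^2-1)\frac{|g'(z)g'(w)|}{|g(z)-g(w)|^2},\qquad z,w\in\D^*.
\]
It is unchanged if $g$ is post-composed with a M\"obius map, and it is covariant under automorphisms of $\D^*$.
Let $d(z,w)$ be the hyperbolic distance in $\D^*$, with curvature $-1$.

\begin{thr}[Infrared bound]\label{thrIR}
Let $c\ge1$. There is $C=C(c)$ such that, for all $\sigma>0$ and all $z,w\in\D^*$ with $d(z,w)\ge1$,
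\[
\E_{\sigma,c}\Big[\chi(z,w)^{(c-1)/16}\Big]\le C\exp\Big\{-\frac{c-1}{24}\,d(z,w)\Big\}.
\]
\end{thr}

Hyperbolic area grows like $e^{d}$, so this bound is integrable at infinity exactly when $c>25$.

\subsection{The low energy limit}

For $\kappa\in(0,4)$, the $\mathrm{SLE}_\kappa$ loop measure is a M\"obius invariant $\sigma$-finite measure on Jordan curves \cite{Zhan}.
Every Jordan curve in $\C$ can be written uniquely as $b+r\,g(\T)$ with $b\in\C$, $r>0$ and $g\in\JJ$.

\begin{thr}\label{thrSLE}
Let $c>25$, and define $\kappa\in(0,4)$ by $c=13+24/\kappa+3\kappa/2$.
As $\sigma\to\infty$, the measures $\nu_{\sigma,c}$ converge weakly on $\JJ$ to a probability measure $\nu_c$.
This limit is the $\mathrm{SLE}_\kappa$ loop measure modulo translations and dilations.
That is, the image of $\d^2b\;r^{-3}\d r\,\d\nu_c(g)$ under $(b,r,g)\mapsto b+r\,g(\T)$ is a constant multiple of the $\mathrm{SLE}_\kappa$ loop measure.
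\end{thr}

\begin{rmrk}
The welding of an $\mathrm{SLE}_\kappa$ loop matches the boundary lengths of two Liouville quantum gravity disks \cite{She,AHS}.
The central charge of that Liouville theory is our $c$.
Theorem \ref{thrSLE} thus gives a rigorous relation between the Schwarzian and Liouville theories, a question raised in \cite{Los24}.
It is different from the limit $c\to\infty$ proposed in \cite{MTV}: here $c$ is fixed, and the Liouville theory appears at large scales.
\end{rmrk}

We turn to correlation functions.
In Section \ref{sectWard} we recall operators $\LL_n$ that make $\C[b_1,b_2,\dots]$ into the vacuum Virasoro module of central charge $c$, with vacuum vector $1$.
In CFT language, $\LL_{-n_1}\cdots\LL_{-n_k}1$ is the expectation on the welded sphere of the corresponding descendant of the identity, inserted at the centre of the bath.
Let $\langle\cdot,\cdot\rangle$ be the invariant Hermitian form of this module, with $\langle1,1\rangle=1$.
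For $\Delta\in\R$ let $v_j$ be the vectors of level $j$ determined by $v_0=1$ and
\begin{equation}\label{eqBlock}
\LL_nv_{j+n}=\big(j+(n-1)\Delta\big)v_j,\qquad n\ge1,\ j\ge0.
\end{equation}
The vacuum block is $\mathcal F_{c,\Delta}(x)=\sum_j\langle v_j,v_j\rangle x^j=1+2\Delta^2x^2/c+\cdots$.

\begin{thr}\label{thrCorr}
Let $c>25$. For all $P,P'\in\C[b_1,b_2,\dots]$,
\begin{equation}\label{eqIshibashi}
\lim_{\sigma\to\infty}\E_{\sigma,c}\big[P\,\overline{P'}\big]=\langle P,P'\rangle.
\end{equation}
Moreover, for all $\Delta\in\R$ and $z\ne w$ in $\D^*$,
\[
\lim_{\sigma\to\infty}\E_{\sigma,c}\left|\frac{g'(z)g'(w)(z-w)^2}{(g(z)-g(w))^2}\right|^{2\Delta}=\mathcal F_{c,\Delta}\left(\frac{|z-w|^2}{|z\bar w-1|^2}\right).
\]
\end{thr}

Formula \eqref{eqIshibashi} says that the disk produces the normalised vacuum Ishibashi state, as predicted in \cite[(1.7)]{ALM}.

\begin{rmrk}
Some restriction on $c$ is necessary.
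Formula \eqref{eqIshibashi} gives $\E|b_1|^2\to2/c$, whereas $|b_1|\le1$, so it fails for $c<2$.
The value $c=25$ corresponds to $\kappa=4$, beyond which SLE is not a simple curve.
We do not determine the limit for $c\le25$.
Nor do we treat the partition function or the higher topologies considered in \cite{ALM}.
\end{rmrk}

\subsection{Related literature}

The Loewner energy was identified with the action of Takhtajan and Teo \cite{TT} by Wang \cite{Wang}.
The Schwarzian action is a derivative of the Loewner energy along equipotentials \cite{VWW}.
It is noted in \cite{LVWW} that no corresponding connection between SLE and the Schwarzian Field Theory was known.
For a different probabilistic approach to JT gravity see \cite{Ang}.

Airault and Malliavin \cite{AM} asked for measures that behave like $e^{-cI/24}$ times a Haar measure on the diffeomorphism group.
Baverez and Jego \cite{BJ} proved that the welding of the SLE loop has the required change of variables formula; see also \cite{FS}.
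We use their theorem to recognise our limit.
Characterising a measure through the irreducibility of a Virasoro module is also an idea found in \cite{BJ}.

The integrability in Theorem \ref{thrConstruction} follows the scheme of Nelson \cite{Nel}.
Theorem \ref{thrIR} is a Gaussian domination bound in the spirit of Fr\"ohlich, Simon and Spencer \cite{FSS}.
The dominated field is the one from Sheffield's quantum zipper \cite{She}, and the moments we estimate are analogues of those used by Rohde and Schramm \cite{RS}.
We use a single reflection followed by the three-lines theorem, a device familiar from modular theory \cite{Bor}.

\subsection{Organisation of the paper}

Section \ref{sectConstr} renormalises the Loewner energy.
Section \ref{sectRP} proves reflection positivity.
Section \ref{sectMain} derives Gaussian domination and the Ward identities, and shows that the Schwarzian term in these identities vanishes when $\phi$ does not degenerate.
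The theorems are proved in Section \ref{sectProofs}.
The Appendix contains a comparison between $\M$ and the Brownian bridge.

\subsection{Preliminaries and notations}

We write $\eta=\log\phi'$, $\hat u(n)$ for Fourier coefficients, $\|\cdot\|_\beta$ for the $C^\beta$ norm when $0<\beta<1$, and $\sinc x=\sin(\pi x)/(\pi x)$.
The upper and right half-planes are $\HH$ and $\C_+$.
For $c\ge1$ we define $Q\ge0$ by $c=1+6Q^2$.
We set $\Dir_U(u)=\frac1\pi\int_U|\nabla u|^2$.
For a function on $\T$, the energy of its harmonic extension is
\[
\Dir(u)=2\sum_n|n||\hat u(n)|^2=\frac1{2\pi^2}\iint(u(s)-u(t))^2\,\Obs(\mathrm{id};s,t)^2\d s\d t,
\]
where $\Obs(\phi;s,t)=\pi\sqrt{\phi'(s)\phi'(t)}/\sin\big(\pi[\phi(t)-\phi(s)]\big)$.
A quadratic form and its polarisation are denoted by the same letter.
The double integral shows that $|\Dir(u,u')|\le C\|u\|_\beta\|u'\|_{\beta'}$ when $\beta+\beta'>1$.

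We put $A(\phi)=e^{\|\eta\|_\infty}(1+\|\eta\|_{9/20})$.
The notation $x\lesssim_Ay$ means $x\le CA^Cy$ for an absolute constant $C$.

We use the classical distortion theorems \cite{Pom} and the following results.

\begin{enumerate}
\item[(F1)] \cite{BLW}.
Let $\mathcal B$ be the law of the Brownian bridge $\xi$ from $0$ to $0$ on $[0,1]$ with variance $\sigma^2$, and let $\PP_\xi(t)=\int_0^te^\xi/\int_0^1e^\xi$.
Up to normalisation, the unquotiented Schwarzian measure is
\[
\d\Mt(\phi)=\exp\Big\{\frac{2\pi^2}{\sigma^2}\int_\T\phi'^{\,2}\Big\}\d\mathcal B(\xi)\d\Theta,\qquad\phi=\Theta+\PP_\xi,\quad\Theta\in\T.
\]
It is the product of Haar measure along the $\SL$-orbits and the finite measure $\M$.
It is invariant under $\phi\mapsto\phi(\cdot+t)$ and $\phi\mapsto-\phi(-\,\cdot)$.
For $\psi\in\Diff^3(\T)$,
\[
\frac{\d\Mt(\psi\circ\phi)}{\d\Mt(\phi)}=\exp\Big\{\frac1{\sigma^2}\int_\T\big[\Schw_\psi+2\pi^2(\psi'^{\,2}-1)\big](\phi)\,\phi'^{\,2}\Big\}.
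\]

\item[(F2)] \cite{TT,Shen,Wang,VW}.
The energy $I$ is a non-negative M\"obius invariant of the welded curve, symmetric in its two sides.
It is finite when $\eta\in H^{1/2}$, and continuous in $\eta\in H^{1/2}$.
Let $\Gamma$ be a Jordan curve through $\infty$, and let $H_1,H_2$ be conformal maps from half-planes onto its two sides, fixing $\infty$.
Then, for every $U$ of finite Dirichlet energy on $\C$, including $U=0$,
\begin{equation}\label{eqVW}
I(\Gamma)+\Dir_\C(U)=\Dir_{\mathrm{dom}\,H_1}\big(U\circ H_1+\log|H_1'|\big)+\Dir_{\mathrm{dom}\,H_2}\big(U\circ H_2+\log|H_2'|\big).
\end{equation}

\item[(F3)] \cite{Sch,TT}.
Let $I(\Gamma)<\infty$, and let $\varrho_n\in[0,1)$ be the singular values of the Grunsky operator of $\Gamma$.
Then $I(\Gamma)=-12\sum_n\log(1-\varrho_n^2)$.
On functions on $\Gamma$ modulo constants, the energies of the harmonic extensions to the two sides have a common orthogonal basis.
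Their ratios on this basis are the numbers $(1+\varrho_n)/(1-\varrho_n)$ and their reciprocals.

\item[(F4)] \cite[Section 1.2]{BJ}.
Let $c$ and $\kappa$ be as in Theorem \ref{thrSLE}.
Restricted to loops surrounding $0$, the $\mathrm{SLE}_\kappa$ loop measure is the product of a scale invariant measure for the conformal radius and a probability measure, the \emph{shape measure}.
Sample a loop from the latter, and take conformal maps $f,g$ onto its two sides with $f(0)=0$, $g(\infty)=\infty$ and independent uniform rotations.
The homeomorphism $\phi=f^{-1}\circ g$ determines the loop up to rotation, and its law $\nu^{\mathrm{SLE}}$ satisfies
\[
\frac{\d\nu^{\mathrm{SLE}}(\psi\circ\phi)}{\d\nu^{\mathrm{SLE}}(\phi)}=\exp\Big\{-\frac c{24}\big[I(\psi\circ\phi)-I(\phi)\big]-2\big[\theta(\psi\circ\phi)-\theta(\phi)\big]\Big\}
\]
for analytic $\psi$.
The same holds with $\phi\circ\psi$ in place of $\psi\circ\phi$.
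The difference of the two infinite energies is defined by integrating the first variation, which is given in \eqref{eqVarI}.
\end{enumerate}

\section{Measure construction}\label{sectConstr}

\subsection{A formula for the Loewner energy}

We first isolate the divergent part of $I$. Define
\[
\mathcal V_\phi(u)=\Dir(u\circ\phi^{-1})-\Dir(u)=\frac1{2\pi^2}\iint(u(s)-u(t))^2\big[\Obs(\phi;s,t)^2-\Obs(\mathrm{id};s,t)^2\big]\d s\d t,
\]
using the last expression when $u\notin H^{1/2}$, and
\[
R(\phi)=\min_{w\in H^{1/2}}\Big\{2\Dir(w)+\mathcal V_\phi(w-\eta/2)+4\int w(\phi'-1)\Big\}-2\int\eta(\phi'+1).
\]

\begin{lmm}\label{lmmR}
The quantity $R(\phi)$ is finite when $A(\phi)<\infty$.
If $A(\phi_1),A(\phi_2)\le A$, then
\[
|R(\phi_1)-R(\phi_2)|\lesssim_A\|\eta_1-\eta_2\|_{2/5}.
\]
If $\eta$ is Lipschitz, then $I(\phi)=\frac12\Dir(\eta)+R(\phi)$.
\end{lmm}

\begin{proof}
For $0<t-s\le1/2$ we have
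\[
\log\frac{\Obs(\phi;s,t)^2}{\Obs(\mathrm{id};s,t)^2}=\eta(s)+\eta(t)-2\log\Big(\frac1{t-s}\int_s^te^\eta\Big)+2\log\frac{\sinc(t-s)}{\sinc(\phi(t)-\phi(s))},
\]
and $\phi(t)-\phi(s)\le1-e^{-\|\eta\|_\infty}/2$.
In particular the ratio on the left is $\lesssim_A1$.
The derivative of the right-hand side in a direction $u$ equals $u(s)+u(t)$ minus twice a weighted average of $u$ over $[s,t]$, plus a term which is $\lesssim_A\|u\|_\infty|t-s|$.
Interpolating linearly between $\eta_1$ and $\eta_2$, and renormalising so that $\int e^\eta=1$, we get
\[
\big|\Obs(\phi_1;s,t)^2-\Obs(\phi_2;s,t)^2\big|\lesssim_A\|\eta_1-\eta_2\|_{2/5}\,|t-s|^{-8/5}.
\]
This includes the case $\phi_2=\mathrm{id}$.
The form $\iint(u(s)-u(t))^2|t-s|^{-8/5}$ is bounded both by $C\Dir(u)$ and by $C\|u\|_{2/5}^2$.
The part of the functional in $R$ that is quadratic in $w$ equals $\Dir(w)+\Dir(w\circ\phi^{-1})\ge\Dir(w)$.
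So a minimiser exists and satisfies $\Dir(w)\lesssim_A1$.
Evaluating each of the two functionals at the minimiser of the other gives the Lipschitz bound.

Now let $\phi$ be smooth, and consider the convex functional
\begin{equation}\label{eqVariational}
\Dir(u)+\Dir\big((u-\eta)\circ\phi^{-1}\big)+4\int\big[(u-\eta)\phi'-u\big].
\end{equation}
For $u=\log|g'|$ we have $(u-\eta)\circ\phi^{-1}=\log|f'|$, so the value is $I(\phi)$.
The first variation there, in a direction $w$, is
\[
4\int w\,\Big[\big(1+\partial_r\log|f'|\big)(\phi)\,\phi'-\big(1+\partial_r\log|g'|\big)\Big].
\]
Both terms in the bracket equal $|g'|$ times the curvature of the welded curve, so the variation vanishes.
Hence $I(\phi)$ is the minimum of \eqref{eqVariational}.
Substituting $u=\eta/2+w$ gives the formula for smooth $\phi$.
It extends to Lipschitz $\eta$ by mollification and (F2).
\end{proof}

Under $\mathcal B$ the coefficients $\hat\eta(n)=\hat\xi(n)$, $n\ge1$, are independent complex Gaussians with $\E|\hat\xi(n)|^2=\sigma^2/(2\pi n)^2$.
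Hence the limit
\[
\Dir^{\mathrm{ren}}(\eta)=\lim_{N\to\infty}\Big(2\sum_{|n|\le N}|n||\hat\eta(n)|^2-\frac{\sigma^2}{\pi^2}\log N\Big)
\]
exists almost surely.
Also $\eta\in C^\beta$ for every $\beta<1/2$, so its partial Fourier sums converge in $C^{9/20}$.
By Lemma \ref{lmmR}, the limit in Theorem \ref{thrConstruction} exists $\Mt$-almost everywhere, and
\begin{equation}\label{eqIren}
\Ir(\phi)=\tfrac12\Dir^{\mathrm{ren}}(\eta)+R(\phi).
\end{equation}
This expression is invariant under $\phi\mapsto\phi(\cdot+t)$.

\subsection{Variation of the energy}

Let $v$ be a real trigonometric polynomial on $\T$ with flow $\psi_t$, and write $\partial_v\Phi(\phi)=\frac{\d}{\d t}\Phi(\psi_t\circ\phi)|_{t=0}$.
In the coordinate $z=e^{2\pi ix}$ this vector field is $V\partial_z$, with $V=2\pi iz\,v$.
Put
\[
\ff=\frac{f-f(0)}{f'(0)}=z+a_2z^2+a_3z^3+\cdots.
\]
Let $[\ff_*V]$ be the sum of the terms of order at most $1$ in the Laurent expansion of $(\ff'V)\circ\ff^{-1}$ at $0$.
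Kirillov's formulae \cite{KY} state that
\begin{equation}\label{eqKirillov}
\partial_v\ff=-\ff'V+[\ff_*V]\circ\ff,\qquad\partial_v\theta=\Re\Res_0\big(V\ff'^{\,2}/\ff^2\big).
\end{equation}
They require no regularity of the welded curve, since the variation is a quasiconformal deformation supported away from it.
For smooth $\phi$ we also have \cite{TT}
\begin{equation}\label{eqVarI}
\partial_vI=4\Re\Res_0\big(V\Schw_\ff\big).
\end{equation}
To check the constant, keep the minimiser $u$ in \eqref{eqVariational} fixed.
Then $U=\log|f'|$ varies on $\T$ by $-(vU'+v')$.
Hence
\[
\partial_vI=-4\int\big(1+\Re(zf''/f')\big)(vU'+v')\d x=-8\pi\int v\Im(z^2\Schw_f)\d x,
\]
which is \eqref{eqVarI}.

\begin{lmm}\label{lmmCocycle}
Suppose that \eqref{eqIren} is defined at $\phi$.
Then it is defined at $\psi_t\circ\phi$, and the difference $\Ir(\psi_t\circ\phi)-\Ir(\phi)$ is the integral of the right-hand side of \eqref{eqVarI} along the flow.
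In particular, $\Ir$ is invariant under $\SL$.
\end{lmm}

\begin{proof}
We have $\log(\psi_t\circ\phi)'=\eta+u$, where $u=\log\psi_t'\circ\phi$ is $C^1$.
So the difference equals
\[
\Dir(\eta,u)+\tfrac12\Dir(u)+R(\psi_t\circ\phi)-R(\phi).
\]
For smooth $\phi$ this is $I(\psi_t\circ\phi)-I(\phi)$.
It is continuous under mollification of $\eta$, by Lemma \ref{lmmR}.
The integral of \eqref{eqVarI} is also continuous, since the welding maps depend continuously on $\phi\in\Diff^1(\T)$.
For M\"obius flows $V$ has no pole, so the residue vanishes.
\end{proof}

\subsection{Measure regularisation}

We need a second approximation, which treats the two half-circles separately.
Let $\phi^0$ be the representative of the class of $\phi$ with $\phi^0(0)=0$, $\phi^0(1/2)=1/2$ and $(\phi^0)'(0)=1$.
Let $\eta^0=\log(\phi^0)'$.
For even $N$, let $\Pi_N$ be piecewise linear interpolation at the points $j/N$.
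On each half-circle put
\[
\eta_N=\Pi_N\eta^0+s_\pm\sin^2(2\pi\tau),
\]
where $s_\pm$ is the unique constant for which $e^{\eta_N}$ has integral $1/2$ over that half-circle.
Let $\phi_N(t)=\int_0^te^{\eta_N}$.
Each half of $\phi_N$ is a function of the same half of $\phi^0$.
The values and derivatives of $\phi_N$ and $\phi^0$ agree at $0$ and $1/2$.

\begin{prp}\label{prpApprox}
Fix $\sigma$. There are constants $E_N=O(\log N)$ such that $I_N=I(\phi_N)-E_N$ satisfies, for every $K$,
\begin{equation}\label{eqApprox}
\M\Big(|I_N-\Ir|+\|\eta_N-\eta^0\|_\infty>N^{-1/40}\Big)=O(N^{-K}).
\end{equation}
For every $p>0$ the function $e^{-p\Ir}$ is integrable, and $e^{-pI_N}\to e^{-p\Ir}$ in $L^1(\M)$.
\end{prp}

\begin{proof}
By Lemma \ref{lmmGauge} and H\"older's inequality, it suffices to prove \eqref{eqApprox} under $\mathcal B$.
All moments of $A=A(\phi)$ are finite there, so we may assume $A\le N^\eps$ for a small fixed $\eps$.

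The M\"obius map taking $\phi$ to $\phi^0$ is determined by $\phi(0)$, $\phi(1/2)$ and $\phi'(0)$.
So $\eta^0=\eta+u$, where $e^{\|u\|_\infty}$ and the Lipschitz constant of $u$ are $\lesssim_A1$.
It follows that $|s_\pm|\lesssim_AN^{-9/20}$.
Write $\eta_N=\Pi_N\eta+u_N$. Then
\[
\|\Pi_N\eta-\eta\|_{2/5}\lesssim_AN^{-1/20},\qquad\|u_N-u\|_{4/5}\lesssim_AN^{-1/5},\qquad A(\phi_N)\lesssim_A1.
\]
By Lemmas \ref{lmmR} and \ref{lmmCocycle},
\begin{align*}
I(\phi_N)&=\tfrac12\Dir(\Pi_N\eta)+\Dir(\Pi_N\eta,u_N)+\tfrac12\Dir(u_N)+R(\phi_N),\\
\Ir(\phi)&=\tfrac12\Dir^{\mathrm{ren}}(\eta)+\Dir(\eta,u)+\tfrac12\Dir(u)+R(\phi^0).
\end{align*}
The last three terms of the two lines differ by $\lesssim_AN^{-1/20}$.

For the first terms, let $\tilde\xi_r=\sum_{n\equiv r\ (N)}\hat\xi(n)$.
The $n$-th Fourier coefficient of $\Pi_N\xi$ is $\sinc^2(n/N)\tilde\xi_n$.
Therefore $\Dir(\Pi_N\xi)=\sum_rw_r|\tilde\xi_r|^2$, where $r$ runs over the non-zero residues with $|r|\le N/2$, and $w_r=2|r|+O(|r|^3/N^2)$.
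Since $\tilde\xi_r-\hat\xi(r)$ has variance $O(N^{-2})$, each variable $w_r|\tilde\xi_r|^2-2|r||\hat\xi(r)|^2$ has variance $O(N^{-2})$.
These variables are independent for distinct $|r|$.
The modes above $N/2$ contribute $O(1/N)$ to the variance of $\Dir^{\mathrm{ren}}$.
So $\frac12(\Dir(\Pi_N\xi)-\Dir^{\mathrm{ren}}(\xi))$ has variance $O(1/N)$.
We define $E_N$ to be its mean, which is $O(\log N)$.
All moments of a centred Gaussian quadratic form are controlled by its variance, and \eqref{eqApprox} follows.

Since $I\ge0$, we have $I_N\ge-C\log N$.
For large $t$, let $N_t$ be the largest even integer with $C\log N_t\le t-2$.
If $N\le N_t$, then $I_N\ge-t$.
If $N>N_t$ and $I_N<-t$, then one of $I_N$ and $I_{N_t}$ differs from $\Ir$ by more than $1$.
By \eqref{eqApprox}, $\sup_N\M(I_N<-t)$ therefore decays faster than any exponential in $t$.
So $e^{-pI_N}$ is uniformly integrable, and it converges in measure.
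\end{proof}

\section{Reflection positivity}\label{sectRP}

In this section and in Section \ref{sectKey} we assume $c=1+6Q^2\ge1$.

\subsection{The Markov property}

\begin{lmm}\label{lmmMarkov}
Under $\M$, conditionally on $(\phi^0)'(1/2)$, the restrictions of $\phi^0$ and of $-\phi^0(-\,\cdot)$ to $[0,1/2]$ are independent and identically distributed.
\end{lmm}

\begin{proof}
The vector $\mathcal X=(\phi(0),\phi(1/2),\phi'(0),\phi'(1/2))$ carries the same information as $\Theta$, $\xi(1/2)$ and the integrals of $e^\xi$ over the two half-circles.
By the Markov property of the bridge, the two halves of $\phi$ are conditionally independent given $\mathcal X$ under $\d\mathcal B\d\Theta$.
The density in (F1) is a product over the two halves, so this remains true under $\Mt$.

Write $\phi=\gamma\circ\phi^0$.
Under $\Mt$, the M\"obius map $\gamma$ is Haar distributed independently of $\phi^0$, and $\mathcal X$ carries the same information as $(\gamma,(\phi^0)'(1/2))$.
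Restricting $\gamma$ to a compact set gives the conditional independence.
The two conditional laws agree by reflection symmetry.
\end{proof}

\subsection{Gluing two halves}

The involution $z\mapsto(z+1)/(z-1)$ maps the bath to $\C_+$ and the disk to the left half-plane.
It sends $\tau=0$ to $\infty$ and $\tau=1/2$ to $0$.
In this coordinate $\phi^0$ is a homeomorphism of $i\R$ that fixes $0$ and $\infty$.
We denote its welding maps by $G$, on $\C_+$, and $F$, on the left half-plane, normalised to fix $\infty$.
Up to an affine map,
\begin{equation}\label{eqDefG}
G(z)=\frac{1}{g\big(\frac{z+1}{z-1}\big)-g(1)}.
\end{equation}
Let $X$ be an independent whole-plane Gaussian free field modulo constants, with covariance $-\log|z-w|$.
Its Cameron--Martin norm is $\frac12\Dir_\C$.
On $\C_+$ we consider the field
\[
Y=X\circ G+Q\log|G'|,
\]
also modulo constants.
We write $\E_X$ for expectation over $X$, and $Y^*(z)=Y(\bar z)$.

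A \emph{half-map} is a diffeomorphism of $[0,1/2]$ with Lipschitz logarithmic derivative, and with derivative $1$ at $0$.
Let $\phi_1,\phi_2$ be half-maps with the same derivative at $1/2$.
We denote by $\phi_{12}$ the circle diffeomorphism which, in the coordinate above, is given by $\phi_1$ on $i\R_+$ and by the mirror image of $\phi_2$ on $i\R_-$.
Its logarithmic derivative is Lipschitz.
We write $G_{12},F_{12},Y_{12}$ for the corresponding objects.
Let $\mathcal A$ be the linear span of the functionals $e^{\int\rho Y}$, where $\rho$ is a complex test function of integral zero supported in the open first quadrant.

\begin{prp}\label{prpGluing}
Fix the derivative at $1/2$. The kernel
\[
\big((\phi_1,B_1),(\phi_2,B_2)\big)\longmapsto e^{-cI(\phi_{12})/24}\,\E_X\Big[B_1(Y_{12})\overline{B_2(Y_{12}^*)}\Big],\qquad B_1,B_2\in\mathcal A,
\]
is positive semi-definite.
\end{prp}

\begin{proof}
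\emph{Step 1: splitting the energy.}
Let $G_j,F_j$ be the welding maps of the symmetric diffeomorphism $\phi_{jj}$.
We choose them to commute with conjugation and to preserve $\R_+$ and $\R_-$.
Let $k_j:\R\to\R$ equal $G_j$ on $\R_+$ and $F_j$ on $\R_-$.
Define $k:\R\to\C$ in the same way from $G_{12}$ and $F_{12}$.
Then $\Gamma=k(\R)\cup\{\infty\}$ is a Jordan curve.

The maps $G_{12}\circ G_1^{-1}$ and $F_{12}\circ F_1^{-1}$ fit together into a homeomorphism $H_1$ from $\HH$ onto one side of $\Gamma$.
It is conformal, because quasiarcs are removable.
In the same way $G_2,F_2$ give a conformal map $H_2$ from the lower half-plane onto the other side.
We have $H_1\circ k_1=H_2\circ k_2=k$.

By the chain rule and (F2), $\log|H_j'|$ has finite Dirichlet energy.
Extend it evenly across $\R$ and apply \eqref{eqVW} to the welded curve of $\phi_{jj}$.
For $j=1$ this shows that $\Dir_\HH(\log|H_1'|)+\frac12I(\phi_{11})$ is the total energy of $\log|G_{12}'|$ and $\log|F_{12}'|$ in the upper half-plane.
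Adding the identity for $j=2$ gives
\begin{equation}\label{eqSplit}
I(\phi_{12})=I(\Gamma)+\tfrac12I(\phi_{11})+\tfrac12I(\phi_{22}).
\end{equation}

\emph{Step 2: the field on the cut.}
The maps $k,k_1,k_2$ are real-analytic on $\R\setminus\{0\}$.
Put $m=Q\log|k'|$ and $m_j=Q\log k_j'$.
Let $\Prob_{12}$ be the law of $y=X\circ k+m$, as a distribution on $\R\setminus\{0\}$ modulo constants.
Let $\Prob_j$ be the law of $X\circ k_j+m_j$, which depends only on $\phi_j$.

Write $\Dir_j(u)$ for the energy of the harmonic extension of $u\circ k_j^{-1}$ to a half-plane.
Through $k$, the forms $\Dir_1$ and $\Dir_2$ are the forms of the two sides of $\Gamma$ in (F3).
The Cameron--Martin norms of $\Prob_j$ and $\Prob_{12}$ are $\Dir_j$ and $\frac12(\Dir_1+\Dir_2)$ respectively.
Since $m-m_j=Q\log|H_j'|\circ k_j$, the identity \eqref{eqVW} for $\Gamma$ gives
\begin{gather*}
\Dir_1(m-m_1)+\Dir_2(m-m_2)=Q^2I(\Gamma),\\
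\Dir_1(m-m_1,u)+\Dir_2(m-m_2,u)=0\quad\text{for all }u\text{ of finite energy}.
\end{gather*}

In the basis of (F3) the three measures are products of one-dimensional Gaussians.
Take two Gaussians with precisions $p_1,p_2$ and means $x_1,x_2$ such that $p_1x_1+p_2x_2=0$.
The geometric mean of their densities is the centred Gaussian density of precision $(p_1+p_2)/2$, multiplied by
\[
\Big(\frac{2\sqrt{p_1p_2}}{p_1+p_2}\Big)^{1/2}e^{-(p_1x_1^2+p_2x_2^2)/4}.
\]
The product of these factors over the basis is
\[
\prod_n(1-\varrho_n^2)^{1/2}\,e^{-Q^2I(\Gamma)/4}=e^{-cI(\Gamma)/24}>0.
\]
By Kakutani's theorem the three measures are equivalent, and
\begin{equation}\label{eqHellinger}
\sqrt{\d\Prob_1\d\Prob_2}=e^{-cI(\Gamma)/24}\d\Prob_{12}.
\end{equation}

\emph{Step 3: conditioning.}
By the Markov property of $X$, the restrictions of $Y_{12}$ to the two quadrants are conditionally independent given $y$.
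In the first quadrant,
\[
Y_{12}=(h_1+X^0)\circ G_1+Q\log|G_1'|.
\]
Here $X^0$ is an independent Dirichlet free field in $\HH$, and $h_1$ is the harmonic extension of $(y-m_1)\circ k_1^{-1}$.
The values of $h_1$, modulo constants, are almost sure limits of pairings of $y-m_1$ with test functions, and so are the same functions of $y$ under equivalent measures.
Hence $\E_X[B_1(Y_{12})\mid y]=\Psi_{\phi_1,B_1}(y)$, where the function $\Psi_{\phi_1,B_1}\in L^2(\Prob_1)$ does not depend on $\phi_2$.
By symmetry, $\E_X[B_2(Y^*_{12})\mid y]=\Psi_{\phi_2,B_2}(y)$.

By \eqref{eqSplit} and \eqref{eqHellinger}, the kernel is the scalar product of the two half-densities
\[
e^{-cI(\phi_{jj})/48}\,\Psi_{\phi_j,B_j}\sqrt{\d\Prob_j},\qquad j=1,2.\qedhere
\]
\end{proof}

\subsection{Chiral observables}

For a complex measure $\mu$ on $\C_+$ with $\int\d|\mu|/\Re z<\infty$, define
\[
W_\mu(G)=\exp\left\{\frac Q2\int\frac{G''}{G'}\d\mu-\frac14\iint\Big[\frac{G'(z)G'(w)}{(G(z)-G(w))^2}-\frac1{(z-w)^2}\Big]\d\mu(z)\d\mu(w)\right\}.
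\]
The two integrands are holomorphic.
By the distortion theorems they are bounded by $C/\Re z$ and $C/(\Re z\Re w)$.
So $W_\mu$ is bounded uniformly in $G$.
For $\mu$ supported in one of the two open quadrants of $\C_+$, put
\[
\NN(\mu)=-\frac12\iint\frac{\d\mu(z)\,\overline{\d\mu(w)}}{(z-\bar w)^2}.
\]

\begin{prp}\label{prpRP}
Let $\mu$ and $\mu'$ be supported in the first and fourth quadrants respectively.
Suppose that both integrate $1/\min(\Re z,|\Im z|)$ absolutely. Then
\[
\Big|\E_{\sigma,c}\big[W_\mu(G)\overline{W_{\mu'}(G)}\big]\Big|\le\exp\Big\{\tfrac12\NN(\mu)+\tfrac12\NN(\mu')\Big\}.
\]
\end{prp}

\begin{proof}
By approximation we may assume that $\mu$ and $\mu'$ have smooth, compactly supported densities.

We first show that
\begin{equation}\label{eqMeanOne}
\E_{\sigma,c}W_\mu(G)=1
\end{equation}
for every such $\mu$ on $\C_+$.
Replace $g$ in \eqref{eqDefG} by $g_\zeta(z)=\zeta g(z/\zeta)$, with $|\zeta|\le1$.
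Then $W_\mu$ is holomorphic in $\zeta\in\D$ and continuous on $\overline\D$.
It equals $1$ at $\zeta=0$, where $G$ is affine.
For $|\zeta|=1$ the map $g\mapsto g_\zeta$ preserves $\nu_{\sigma,c}$.
So \eqref{eqMeanOne} follows from the mean value property.

Let $\partial=\partial_z$, and define
\[
B_\mu(Y)=\exp\Big\{\int\partial Y\d\mu-\tfrac12\E_X\Big(\int\partial X\d\mu\Big)^2\Big\}.
\]
Off the diagonal, $\E_X[\partial X(z)\partial X(w)]=-\frac12(z-w)^{-2}$ and $\E_X[\partial X(z)\overline{\partial X(w)}]=0$.
So, if $\mu_1$ and $\mu_2$ have disjoint supports,
\begin{equation}\label{eqWick}
\begin{aligned}
\E_X\big[B_{\mu_1}B_{\mu_2}\big]&=W_{\mu_1+\mu_2}(G)\exp\Big\{-\frac12\iint\frac{\d\mu_1(z)\d\mu_2(w)}{(z-w)^2}\Big\},\\
\E_X\big[B_{\mu_1}\overline{B_{\mu_2}}\big]&=W_{\mu_1}(G)\overline{W_{\mu_2}(G)}.
\end{aligned}
\end{equation}
Also $\overline{B_\mu(Y^*)}=B_{\mu^*}(Y)$, where $\mu^*$ is the complex conjugate of the mirror image of $\mu$.

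Consider the span of all $B_\mu$ and $\overline{B_\mu}$ with $\mu$ supported in the first quadrant.
On it define
\[
(B,B')=\E_{\sigma,c}\E_X\big[B(Y)\overline{B'(Y^*)}\big].
\]
We claim that this form is positive semi-definite.
Replace the weight $e^{-c\Ir/24}$ by $e^{-cI_N/24}$, and build $G$ from $\phi_N$.
By Lemma \ref{lmmMarkov}, the two halves of $\phi_N$ are conditionally independent half-maps with the same law.
By Proposition \ref{prpGluing}, the modified $(B,B)$ is thus an average of integrals of a bounded positive semi-definite kernel against the square of a probability measure.
Such integrals are non-negative.
By \eqref{eqWick}, the expectation over $X$ is a bounded continuous function of $\phi_N\in\Diff^1(\T)$.
Proposition \ref{prpApprox} lets us send $N\to\infty$, which proves the claim.

Take $B=B_\mu$ and $B'=\overline{B_{\mu'^*}}$.
By \eqref{eqWick} and \eqref{eqMeanOne},
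\[
(B,B')=\E_{\sigma,c}\big[W_\mu\overline{W_{\mu'}}\big],\qquad(B,B)=e^{\NN(\mu)},\qquad(B',B')=e^{\NN(\mu')}.
\]
The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\section{Main calculations}\label{sectMain}

\subsection{Key Lemma}\label{sectKey}

Proposition \ref{prpRP} requires the holomorphic and antiholomorphic sources to lie on opposite sides of the real axis.
We now bring them together.
The resulting bound says that exponential moments of $Y$ are at most those of the free boundary Gaussian free field on $\C_+$, for every $\sigma$.

\begin{lmm}\label{lmmKey}
For all $\sigma>0$, $a\in\R$ and $z\ne w$ in $\C_+$,
\[
\E_{\sigma,c}\left[\Big|\frac{G'(z)}{G'(w)}\Big|^{aQ}\,|G'(z)G'(w)|^{-a^2/2}\,\Big|\frac{G(z)-G(w)}{z-w}\Big|^{a^2}\right]\le\left(\frac{|z+\bar w|^2}{4\Re z\Re w}\right)^{a^2/2}.
\]
\end{lmm}

\begin{proof}
We use the coordinate $s=\log z$, which ranges over the strip $|\Im s|<\pi/2$.
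Let $m$ be an entire function with Gaussian decay in every horizontal strip.
For $|y|<\pi/2$, consider the measure $m(\log z)\d z$ on the ray $\arg z=y$.
By Cauchy's theorem, the corresponding observable does not depend on $y$.
We denote it by $W[m]$.

For $0<|y|<\pi/2$, the value of $\NN$ on this measure is
\[
-\frac18\iint\frac{m(s)\overline{m(s')}}{\sinh^2\big((s-\bar s')/2\big)}\d s\,\overline{\d s'},
\]
with both integrals taken over $\R+iy$.
Here we can move both contours to $\R+i\pi/2$ if $y>0$, and to $\R-i\pi/2$ if $y<0$.
Put $m_t=m(\cdot-t)$.
For $\Im t=\pi/2$, represent $m_t$ on a ray with $y>0$ and $m_{\bar t}$ on a ray with $y<0$.
After moving the contours, both values of $\NN$ are seen to equal
\[
\NN_0(m)=\frac18\iint_{\R^2}\frac{m(x)\overline{m(x')}}{\cosh^2\big((x-x')/2\big)}\d x\d x'.
\]

Now define
\[
Z(t)=\E_{\sigma,c}\Big[W[m_t]\,\overline{W[m_{\bar t}]}\Big].
\]
Computing on the ray $y=0$, we see that $Z$ is entire and bounded on horizontal strips.
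By Proposition \ref{prpRP}, $|Z|\le e^{\NN_0(m)}$ on the line $\Im t=\pi/2$.
Since $Z(\bar t)=\overline{Z(t)}$, the same bound holds on $\Im t=-\pi/2$.
The three-lines theorem gives
\begin{equation}\label{eqDomination}
\E_{\sigma,c}\big|W[m]\big|^2=Z(0)\le e^{\NN_0(m)}.
\end{equation}

Finally, take
\[
m(s)=\frac{a}{\sqrt{2\pi\eps}}\int_{\log w}^{\log z}e^{-(s-s')^2/2\eps}\d s'.
\]
For $u$ holomorphic in the strip and bounded on closed substrips, shifting the contour shows that $\int_\R mu$ converges boundedly to $a\int_{\log w}^{\log z}u$ as $\eps\to0$.
So \eqref{eqDomination} passes to the limit, with the measure $a\d z$ on a path from $w$ to $z$.
The kernel in the definition of $W_\mu$ is the mixed derivative of $\log\frac{G(z)-G(w)}{z-w}$.
Hence $|W|^2$ becomes the expression under the expectation in the statement.
At the same time, $\NN_0$ becomes
\[
\frac{a^2}2\int_w^z\!\!\int_{\bar w}^{\bar z}\frac{\d x\d x'}{(x+x')^2}=\frac{a^2}2\log\frac{|z+\bar w|^2}{4\Re z\Re w}.\qedhere
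\]
\end{proof}

\subsection{Ward identities}\label{sectWard}

Post-composition does not act on the quotient, so we mark a point in the gravitating region.
Let $\nu^\bullet_\sigma$ be the probability measure on $\Diff^1(\T)$ proportional to
\[
e^{-c\Ir/24-2\theta}\d\Mt,
\]
and let $\E^\bullet_\sigma$ be its expectation.
The orbit above $g$ consists of all conformal maps $f:\D\to\Omega$.
With $\zeta=f(0)$ and $\vartheta=\arg f'(0)$, its Haar measure is $|f'(0)|^{-2}\d^2\zeta\d\vartheta$.
Since $e^{-2\theta}=|f'(0)|^2$, we get
\begin{equation}\label{eqMarked}
\d\nu^\bullet_\sigma\ \propto\ \mathbf 1_{\zeta\in\Omega}\,\d^2\zeta\d\vartheta\,\d\nu_{\sigma,c}(g).
\end{equation}
This can be normalised because $\Omega$ lies in the disk of radius $2$.

Define
\[
\lambda(x)=\sigma^{-2}\phi'\big(\phi^{-1}(x)\big),\qquad\Lambda=\int_\T\lambda=\sigma^{-2}\int_\T\phi'^{\,2}.
\]
For smooth $u$ we have $\int u\lambda=\sigma^{-2}\int u(\phi)\phi'^{\,2}$, and so
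\begin{equation}\label{eqVarLambda}
\partial_v\int u\lambda=\int(2uv'+u'v)\lambda.
\end{equation}
Put
\[
T_v=-2\Re\Res_0\Big[V\Big(\frac c{12}\Schw_\ff+\frac{\ff'^{\,2}}{\ff^2}\Big)\Big],\qquad J_v=T_v+\int(v'''+4\pi^2v')\lambda.
\]

\begin{lmm}\label{lmmIBP}
Let $\Phi$ be continuously differentiable along the flow of $v$.
If $\Phi$ and $\partial_v\Phi+J_v\Phi$ are bounded, then $\E^\bullet_\sigma[\partial_v\Phi+J_v\Phi]=0$.
The same holds for $\nu^{\mathrm{SLE}}$, with $T_v$ in place of $J_v$.
\end{lmm}

\begin{proof}
By (F1), \eqref{eqKirillov} and Lemma \ref{lmmCocycle},
\[
w_t(\phi):=\frac{\d\nu_\sigma^\bullet(\psi_t\circ\phi)}{\d\nu_\sigma^\bullet(\phi)}=\exp\int_0^tJ_v(\psi_s\circ\phi)\d s.
\]
Thus
\[
\Phi(\psi_t\circ\phi)w_t(\phi)-\Phi(\phi)=\int_0^t(\partial_v\Phi+J_v\Phi)(\psi_s\circ\phi)\,w_s(\phi)\d s.
\]
The left-hand side has mean zero.
By Fubini's theorem the right-hand side has mean $t\,\E_\sigma^\bullet[\partial_v\Phi+J_v\Phi]$.
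For $\nu^{\mathrm{SLE}}$ we use (F4) in place of (F1).
\end{proof}

Let $h\ge0$ and let $V$ be a Laurent polynomial.
On the algebra $\mathcal P=\C[a_2,a_3,\dots]$ of polynomials in the coefficients of $\ff$, define
\[
\LL_VP=\d P\big(\ff'V-[\ff_*V]\circ\ff\big)+\Res_0\Big[V\Big(\frac c{12}\Schw_\ff+h\frac{\ff'^{\,2}}{\ff^2}\Big)\Big]P,
\]
and write $\LL_n=\LL_{z^{n+1}}$.
Give $a_k$ the degree $k-1$.
By \cite{KY}, the $\LL_n$ represent the Virasoro algebra with central charge $c$.
The operator $\LL_n$ lowers the degree by $n$, and $\LL_0$ is the degree plus $h$.
So $1$ is a highest weight vector of weight $h$.

For $h=1$, formula \eqref{eqKirillov} gives
\begin{equation}\label{eqLV}
\partial_v\big(P\overline{P'}\big)+T_vP\overline{P'}=-(\LL_VP)\overline{P'}-P\,\overline{\LL_VP'}.
\end{equation}
Real $v$ correspond to sums of the fields $V=\alpha z^{1+n}-\bar\alpha z^{1-n}$, with $\alpha\in\C$.
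So \eqref{eqLV} has mean zero for all $v,P,P'$ if and only if
\begin{equation}\label{eqWard}
\E\big[(\LL_nP)\overline{P'}\big]=\E\big[P\,\overline{\LL_{-n}P'}\big]\qquad\text{for all }n,P,P'.
\end{equation}

Let $\mathcal P_0\subset\mathcal P$ consist of the polynomials invariant under $\ff\mapsto\ff/(1+x\ff)$, $x\in\C$.
If we take $1/\ff(z)=g(1/z)+\mathrm{const}$, then $\mathcal P_0=\C[b_1,b_2,\dots]$, and $b_n$ has degree $n+1$.
For $h=0$ the operators $\LL_n$ preserve $\mathcal P_0$.
Indeed, $\Schw_\ff$ is M\"obius invariant, and $[\ff_*V]$ is M\"obius covariant up to a multiple of $\zeta^2\partial_\zeta$, which acts trivially on $\mathcal P_0$.
These are the operators in Theorem \ref{thrCorr}.

\begin{lmm}\label{lmmUnique}
Let $c>1$.
For $h=1$, at most one probability measure on normalised univalent functions $\ff$ satisfies \eqref{eqWard} on $\mathcal P$.
For $h=0$, the space $\mathcal P_0$ is the vacuum module, and \eqref{eqWard} on $\mathcal P_0$ implies $\E[P\overline{P'}]=\langle P,P'\rangle$.
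\end{lmm}

\begin{proof}
For $c>1$, the level $j$ of the irreducible module of highest weight $1$ has dimension equal to the number of partitions of $j$.
For highest weight $0$, it is the number of partitions of $j$ with no part equal to $1$; see \cite{KR}.
These are the dimensions of the degree $j$ parts of $\mathcal P$ and $\mathcal P_0$.
The submodule generated by $1$ has the irreducible module as a quotient, so in both cases it is the whole space.
Therefore \eqref{eqWard} and $\E[1]=1$ determine all the moments $\E[P\overline{P'}]$.
The normalised univalent functions form a compact set, so these moments determine the measure.
\end{proof}

\subsection{Irrelevance of the Schwarzian term}

The parameter $\sigma$ enters Lemma \ref{lmmIBP} only through $\lambda$.
We show that $\lambda$ has a uniform modulus of continuity.
This forces it to vanish in the limit unless $\phi$ degenerates.

\begin{prp}\label{prpIrrelevant}
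Let $\sigma\to\infty$ along a sequence.
Suppose that, for every arc $J\subset\T$, the variables $1/|\phi^{-1}(J)|$ are tight under $\nu_\sigma^\bullet$.
Then $\Lambda\to0$ in probability.
\end{prp}

\begin{proof}
Put $\ell=\lambda/(1+\Lambda)$, so that $\int\ell\le1$.
We claim that
\begin{equation}\label{eqHolderEll}
\sup_\sigma\E^\bullet_\sigma\|\ell\|_{1/8}<\infty.
\end{equation}
The constants below depend only on $c$.

Let $K_j$, $j\ge1$, be the kernels of a smooth Littlewood--Paley decomposition on $\T$, with frequencies $2^j\le|n|\le2^{j+2}$.
The remaining low frequency part of $\ell$ is bounded in $C^1$.
Fix $x\in\T$ and $j\ge1$, and put $\delta=2^{-j}$ and $u=K_j(x-\cdot)$.
Let $v$ be the trigonometric polynomial with the same frequencies as $u$ that solves $v'''+4\pi^2v'=u$.
With $\omega(y)=\delta^{-1}(1+|y|/\delta)^{-2}$, the standard kernel estimates give
\[
|u^{(k)}|\le C\delta^{-k}\omega(x-\cdot),\qquad|v^{(k)}|\le C\delta^{3-k}\omega(x-\cdot),\qquad k=0,1.
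\]

The function $\frac c{12}z^2\Schw_\ff+(z\ff'/\ff)^2$ is holomorphic in $\D$ and bounded by $C(1-|z|)^{-2}$.
Only the negative frequencies of $v$ contribute to the residue in $T_v$.
Their sum has $L^1$ norm $O(\delta^3)$ on the circle $|z|=e^{-\delta}$.
Computing the residue on this circle gives $|T_v|\le C\delta$.

Let $S=\int u\lambda=(K_j*\lambda)(x)$, so that $J_v=T_v+S$ and $|S|\le C\Lambda/\delta$.
By \eqref{eqVarLambda},
\[
|\partial_vS|\le C\delta\,(\omega*\lambda)(x),\qquad|\partial_v\Lambda|\le C\delta^2(\omega*\lambda)(x).
\]
For $p\in\{2,4\}$, apply Lemma \ref{lmmIBP} to $\Phi=S^{p-1}(1+\Lambda)^{-p}$.
Writing $q=(K_j*\ell)(x)=S/(1+\Lambda)$, we obtain
\[
\E_\sigma^\bullet[q^p]\le C\delta\,\E_\sigma^\bullet\big[(\omega*\ell)(x)\,q^{p-2}\big]+C\delta\,\E_\sigma^\bullet|q|^{p-1}.
\]
The variable $q$ is bounded, so by Young's inequality we can absorb its powers into the left-hand side.
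Integrating over $x$ then gives
\[
\E_\sigma^\bullet\int|K_j*\ell|^p\le C\delta^{p/2}\Big(1+\E_\sigma^\bullet\int\ell^{p/2}\Big).
\]
For $p=2$ the right-hand side is at most $C\delta$.
Summing over $j$ shows that $\E_\sigma^\bullet\int\ell^2\le C$.
For $p=4$ the right-hand side is then at most $C\delta^2$.
Bernstein's inequality gives $\E_\sigma^\bullet\|K_j*\ell\|_\infty\le C\delta^{1/4}$, and \eqref{eqHolderEll} follows.

For every arc $J$ we have $\int_J\d x/\lambda=\sigma^2|\phi^{-1}(J)|$.
By the hypothesis, $\min_J\ell\le\min_J\lambda\to0$ in probability.
Covering $\T$ by finitely many short arcs and using \eqref{eqHolderEll}, we get $\sup\ell\to0$ in probability.
Since $\Lambda/(1+\Lambda)=\int\ell$, the proof is complete.
\end{proof}

\section{Proofs of the main results}\label{sectProofs}

\subsection{Proof of Theorem \ref{thrConstruction}}

The existence of the limit is \eqref{eqIren}.
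The invariance is Lemma \ref{lmmCocycle}, and the integrability is Proposition \ref{prpApprox}. \qed

\subsection{Proof of Theorem \ref{thrIR}}

The geodesic from $z$ through $w$ ends at a point of $\T$.
By rotation invariance we may assume that this point is $1$.
Passing to $\C_+$, and keeping the names $z$ and $w$, we have $\Im z=\Im w$ and $\Re z=e^{-d}\Re w$, where $d=d(z,w)\ge1$.

Put $r_z=2|G'(z)|\Re z$, so that $\chi=r_zr_w/|G(z)-G(w)|^2$.
By Koebe's theorem, $|G(z)-G(w)|\ge r_w/C$.
Hence $\chi\le Cr_z/r_w$.

Apply Lemma \ref{lmmKey} with $a=Q/2$, and let $t=aQ-a^2/2=3Q^2/8$.
The expression under the expectation is
\[
e^{td}\Big(\frac{r_z}{r_w}\Big)^t\Big(\frac{|G(z)-G(w)|}{r_w}\Big)^{a^2}\Big(\frac{2\Re w}{|z-w|}\Big)^{a^2}\ \ge\ \frac1C\,e^{td}\chi^t.
\]
The bound in the lemma is $\cosh(d/2)^{a^2}\le e^{a^2d/2}$.
Therefore $\E_{\sigma,c}[\chi^t]\le Ce^{-Q^2d/4}$.
It remains to note that $t=(c-1)/16$ and $Q^2/4=(c-1)/24$. \qed

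\subsection{Proof of Theorem \ref{thrSLE}}

\emph{Step 1: tightness.}
Let $t=3Q^2/8$.
Since $c>25$, we can fix $\beta$ with $0<\beta<Q^2/4-1$.
Write $\delta_z=|z|-1$, and fix $\eps>0$.
For $1<|z|,|w|\le3$ with $|z-w|\ge\eps/2$, we have $e^{-d(z,w)}\le C_\eps\delta_z\delta_w$.
Theorem \ref{thrIR}, together with the distortion theorem when $d(z,w)<1$, gives
\[
\sup_\sigma\E_{\sigma,c}\iint\chi(z,w)^t(\delta_z\delta_w)^{-\beta-2}\d^2z\d^2w<\infty,
\]
where the integral is over this set of pairs.
The function $|g'(z)g'(w)/(g(z)-g(w))^2|^t$ is subharmonic in each variable.
By the mean value inequality,
\begin{equation}\label{eqTwoPoint}
\frac{|g'(z)g'(w)|}{|g(z)-g(w)|^2}\le K_\eps(\delta_z\delta_w)^{\beta/t-1}\qquad\text{for }1<|z|,|w|\le2,\ |z-w|\ge\eps,
\end{equation}
where $\E_{\sigma,c}K_\eps^t$ is bounded in $\sigma$.
The same argument with $w=\infty$, where $\chi=(|z|^2-1)|g'(z)|$, gives
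\begin{equation}\label{eqOnePoint}
|g'(z)|\le K\delta_z^{\beta/t-1}\qquad\text{for }1<|z|\le2,
\end{equation}
where $\E_{\sigma,c}K^t$ is bounded in $\sigma$.

By \eqref{eqOnePoint}, $g$ is H\"older continuous up to $\T$, with norm controlled by $K$.
Now let $z,w\in\T$ with $|z-w|\ge\eps$.
Integrating \eqref{eqTwoPoint} over the radial segments $[z,2z]$ and $[w,2w]$ gives
\[
\left|\log\Big|\frac{(g(z)-g(w))(g(2z)-g(2w))}{(g(z)-g(2w))(g(2z)-g(w))}\Big|\right|\le CK_\eps.
\]
By the distortion theorems, $|g(2z)-g(2w)|$ is bounded above, and the two factors in the denominator are bounded below.
So $|g(z)-g(w)|\ge e^{-CK_\eps}/C$.

Bounds on $K$ and on all the $K_{1/n}$ therefore confine $g$ to a compact subset of $\JJ$.
Hence the family $(\nu_{\sigma,c})_\sigma$ is tight.

\medskip
\emph{Step 2: the marked measures.}
Let $\nu_{\sigma,c}\to\nu$ along a sequence $\sigma\to\infty$.
By Skorokhod's theorem we may assume that $g_\sigma\to g$ in $\JJ$ almost surely.
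The limit $g$ is H\"older continuous, so $g(\T)$ has zero area \cite{JM}.
For $\zeta\notin g(\T)$, winding numbers show that $\mathbf 1_{\Omega_\sigma}(\zeta)\to\mathbf 1_\Omega(\zeta)$.
For $\zeta\in\Omega$, the Riemann maps with given $(\zeta,\vartheta)$ converge uniformly on $\overline\D$, by Rad\'o's theorem \cite[Section 2.3]{Pom}.

It follows from \eqref{eqMarked} that the pair $(\phi,\ff)$ converges in law under $\nu_\sigma^\bullet$, with the uniform topology for $\phi$.
The limit law $\nu^\bullet$ is given by \eqref{eqMarked} with $\nu$ in place of $\nu_{\sigma,c}$.
Under $\nu^\bullet$ the map $\phi$ is a homeomorphism.
So Proposition \ref{prpIrrelevant} applies, and $\Lambda\to0$ in probability.

\medskip
\emph{Step 3: identification.}
Apply Lemma \ref{lmmIBP} to $\Phi=P\overline{P'}/(1+\Lambda)$, with $P,P'\in\mathcal P$ and a fixed $v$.
Polynomials in the coefficients of $\ff$ are bounded.
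Both $\partial_v\Lambda$ and $J_v-T_v$ are $O(\Lambda)$.
By \eqref{eqLV},
\[
\E_\sigma^\bullet\left[\frac{(\LL_VP)\overline{P'}+P\,\overline{\LL_VP'}}{1+\Lambda}\right]=O\Big(\E_\sigma^\bullet\frac\Lambda{1+\Lambda}\Big)\longrightarrow0.
\]
So the law of $\ff$ under $\nu^\bullet$ satisfies \eqref{eqWard} with $h=1$.
By Lemma \ref{lmmIBP}, so does its law under $\nu^{\mathrm{SLE}}$.
These laws coincide, by Lemma \ref{lmmUnique}.
Both measures are invariant under rotations on either side, so $\nu^\bullet=\nu^{\mathrm{SLE}}$.

Let $\mathfrak m$ be the image of $\d^2b\;r^{-3}\d r\,\d\nu(g)$ under $(b,r,g)\mapsto b+r\,g(\T)$.
It is invariant under translations and dilations.
The loop surrounds $0$ exactly when $b=-r\zeta$ with $\zeta\in\Omega$.
In these variables the measure is $\mathbf 1_{\zeta\in\Omega}\d^2\zeta\;r^{-1}\d r\,\d\nu(g)$.
So the restriction of $\mathfrak m$ to such loops is the product of a scale invariant measure and the shape measure.
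By translation invariance, $\mathfrak m$ is a multiple of the $\mathrm{SLE}_\kappa$ loop measure.
This determines the probability measure $\nu$, so the whole family converges. \qed

\subsection{Proof of Theorem \ref{thrCorr}}

The observables in the statement are bounded and continuous on $\JJ$.
It is therefore enough to compute their expectations under $\nu_c$.

By the previous proof, $e^{2\theta}\d\nu^{\mathrm{SLE}}$ is the product of $\nu_c$ and Haar measure along the orbits.
By (F4), its Radon--Nikodym derivative under $\phi\mapsto\phi\circ\psi$ is
\[
\exp\Big\{-\frac c{24}\big[I(\phi\circ\psi)-I(\phi)\big]\Big\}.
\]
This function is constant on orbits.
Pre-composition commutes with the action of $\SL$, and so preserves Haar measure along the orbits.
Hence $\nu_c$ itself has the same Radon--Nikodym derivative.
In particular, $\nu_c$ is invariant under pre-composition with M\"obius maps.

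The inversion $z\mapsto1/z$ exchanges the two sides of the curve.
It turns pre-composition into post-composition, and $g$ into the univalent function $\ff(x)=1/(g(1/x)-\zeta)$.
The proof of Lemma \ref{lmmIBP} applies with the term in $\theta$ removed.
It gives \eqref{eqWard} on $\mathcal P_0$ with $h=0$.
Now \eqref{eqIshibashi} follows from Lemma \ref{lmmUnique}.

For the two-point function, M\"obius invariance lets us take $w=\infty$.
The observable is then $|g'(z)|^{2\Delta}$.
With $x=1/z$, expand
\[
g'(z)^\Delta=\big(x^2\ff'(x)/\ff(x)^2\big)^\Delta=\sum_{j\ge0}v_jx^j.
\]
Here $v_j\in\mathcal P_0$ has degree $j$, and the series converges uniformly in $g$.
For $n\ge1$ the operator $\LL_n$ is the derivative in the direction $x^{n+1}\ff'$.
So it acts on $(\ff'/\ff^2)^\Delta$ as $x^{n+1}\partial_x+(n+1)\Delta x^n$.
Comparing coefficients gives the recursion \eqref{eqBlock}.
Different levels are orthogonal, and \eqref{eqIshibashi} yields
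\[
\int|g'(z)|^{2\Delta}\d\nu_c=\sum_j\langle v_j,v_j\rangle|z|^{-2j}=\mathcal F_{c,\Delta}\big(|z|^{-2}\big).\qquad\qed
\]

\appendix
\section{Comparison with the Brownian bridge}

\begin{lmm}\label{lmmGauge}
Let $\mathcal E$ be the set of $\phi$ that map each of the three arcs $[j/3,(j+1)/3]$ to an arc of length less than $2/5$.
Then $\M$ is a constant multiple of the image of $\mathbf 1_{\mathcal E}\d\Mt$ in the quotient.
Under the latter measure, the law of $\xi$ has a density in $L^{3/2}(\mathcal B)$.
\end{lmm}

\begin{proof}
The group $\SL$ acts simply transitively on positively ordered triples of points.
So $\mathcal E$ meets every orbit in a set of the same finite, positive Haar measure.
This gives the first claim.

Let $\mathcal B^a_s$ be the law of the bridge on $[0,1]$ from $0$ to $a$ with variance $s$, multiplied by $(2\pi s)^{-1/2}e^{-a^2/2s}$.
We use two identities from \cite[Sections 2.2, 3.4 and 4.1]{Los24}.
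For $0<\alpha<\pi$, let $f_\alpha(t)=\frac12\big[1+\tan(\alpha(t-\frac12))/\tan\frac\alpha2\big]$.
For non-negative $\Phi$ and for $z<0$,
\begin{gather*}
\int\Phi(\PP_\xi)\d\mathcal B^a_s=\frac{\sin\alpha}\alpha\int\Phi(f_\alpha\circ\PP_\xi)\exp\Big\{\frac{2\alpha^2}s\int\PP_\xi'^{\,2}-\frac{2\alpha\tan\frac\alpha2}s\big(\PP_\xi'(0)+\PP_\xi'(1)\big)\Big\}\d\mathcal B^a_s,\\
\int\exp\Big\{\frac zs\sqrt{\PP_\xi'(0)\PP_\xi'(1)}\Big\}\d\mathcal B^a_s=\frac1{\sqrt{2\pi s}}\exp\Big\{-\frac2s\arccosh^2\Big(\cosh\frac a2-\frac z4\Big)\Big\}.
\end{gather*}
Here $\arccosh^2=-\arccos^2$ on $(-1,1)$.
The second identity extends to $z<4\cosh\frac a2$, because the Laplace transform of a positive measure converges up to its first real singularity.

Take $\Phi(\PP)=\exp\big\{\frac4s\sin^2\frac\alpha2\,(\PP'(0)+\PP'(1))\big\}$.
Note that $f_\alpha'(0)=f_\alpha'(1)=\alpha/\sin\alpha$, and that $\PP'_\xi(0)+\PP'_\xi(1)=2\cosh\frac a2\sqrt{\PP'_\xi(0)\PP'_\xi(1)}$.
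For $\alpha<\pi/2$ the two identities give
\[
n(a):=\int\exp\Big\{\frac{2\alpha^2}s\int\PP_\xi'^{\,2}\Big\}\d\mathcal B^a_s=\frac{\alpha}{\sin\alpha\,\sqrt{2\pi s}}\exp\Big\{-\frac2s\arccosh^2\Big(\cos\alpha\cosh\frac a2\Big)\Big\}.
\]
This function is bounded and integrable.

Now split $\xi$ into its three thirds, and rescale each to a path $\xi_j$ on $[0,1]$ with variance $s=\sigma^2/3$.
If the image of the $j$-th arc has length $L_j$, then this arc contributes $3L_j^2\int\PP_{\xi_j}'^{\,2}$ to $\int\phi'^{\,2}$.
On $\mathcal E$ we therefore have
\[
\frac32\cdot\frac{2\pi^2}{\sigma^2}\int\phi'^{\,2}\le\sum_j\frac{2\alpha^2}s\int\PP_{\xi_j}'^{\,2},\qquad\alpha^2=\frac6{25}\pi^2<\frac{\pi^2}4.
\]
By the Markov property, the integral of the power $3/2$ of the density is at most a constant times $(n*n*n)(0)$, which is finite.
\end{proof}

\end{document}
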